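\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\WDiv}{\operatorname{WDiv}}
\newcommand{\CDiv}{\operatorname{CDiv}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
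\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\RG}{\mathbf{R}\Gamma}

\begin{document}

\title[A local N\'eron--Severi theorem and Danilov's conjecture]
{A local N\'eron--Severi theorem and Danilov's conjecture: with an application to the divisor class groups of splinters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\em Mathematics Subject Classification\/}: 13C20, 13A35, 13B40, 13F40, 14B05}
\keywords{Divisor class group, N\'eron--Severi group, splinter, pseudo-rational singularity, Artin approximation.}

\begin{abstract}
We prove that the divisor class group of an excellent Henselian normal local ring is finitely generated modulo algebraic equivalence, in every characteristic and for every residue field. We deduce Danilov's conjecture for all excellent normal local rings $R$: the map $\Cl(R)\to\Cl(R\llbracket t\rrbracket)$ is bijective if and only if the class group of the strict Henselization is finitely generated. It follows that the class group of an excellent local ring is finitely generated if the ring is pseudo-rational, or is a splinter of positive residue characteristic. For non-excellent splinters this fails.
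\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Mild singularities are expected to have small divisor class groups. A two-dimensional rational singularity has finite class group (\cite{Lip69}), and in characteristic zero resolution of singularities gives finite generation for rational singularities of any dimension (see \cite{Dan72}, \cite{Kaw88}).

In positive and mixed characteristic, the general results known in higher dimension concern torsion. Polstra \cite{Pol22} showed that $\Cl(R)_{\rm tor}$ is finite for an $F$-finite strongly $F$-regular local ring $R$, and Martin \cite{Mar20} bounded its order in terms of the $F$-signature. Ishiro, Nakazato and Shimomoto \cite[Main Theorem 2]{INS25} carried Polstra's theorem to mixed characteristic by tilting perfectoid towers. They proved that the prime-to-$p$ part of $\Cl(R)_{\rm tor}$ is finite if $R$ is a local log-regular ring with perfect residue field and $\widehat{R^{\sh}}[\frac1p]$ is locally factorial. For log-regular rings, Gabber and Ramero compute the whole class group from the monoid (\cite[Corollary 12.6.43]{GR}). Cai, Lee, Ma, Schwede and Tucker \cite[Theorem D]{CLMST} proved that $\Cl(R)_{\rm tor}$ is finite for BCM-regular rings.

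Polstra asked whether the class group of a strongly $F$-regular local ring is finitely generated (\cite[Question 1]{Pol22}). Carvajal-Rojas and St\"abler \cite{CS20} proved this in dimension three for perfect residue fields, using resolution of threefolds and Boutot's local Picard scheme \cite{Bou78}. To our knowledge the question has remained open in higher dimension.

We approach these problems through a finiteness theorem for arbitrary normal singularities. Call two divisor classes of a local ring $R$ \emph{algebraically equivalent} if they are the values, at two sections, of a divisor class on a smooth $R$-scheme with connected closed fiber. Their differences generate a subgroup $\Cl^0(R)$, and we put $\NS(R):=\Cl(R)/\Cl^0(R)$ (Definition \ref{def:NS}).

\begin{maintheorem}[Theorem \ref{thm:NS}]\label{mt1}
Let $R$ be an excellent Henselian normal local ring. Then $\NS(R)$ is finitely generated.
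\end{maintheorem}

A Noetherian normal domain $R$ is said to have \emph{discrete divisor class group} (DCG) if $\Cl(R)\to\Cl(R\llbracket t\rrbracket)$ is bijective. Danilov \cite{Dan72} conjectured that, for local $R$, this holds exactly when $\Cl(R^{\sh})$ is finitely generated. He treated rings of characteristic zero and equicharacteristic isolated singularities. Lipman \cite[Theorem 1]{Lip74}, in part following Boutot, outlined a proof that finite generation implies DCG for complete rings with algebraically closed residue field. We prove both implications for all excellent rings.

\begin{maintheorem}[Theorem \ref{thm:Danilov}]\label{mt2}
An excellent normal local ring $R$ has DCG if and only if $\Cl(R^{\sh})$ is finitely generated.
\end{maintheorem}

Since DCG can be checked by deformation theory, we obtain the following result.

\begin{maintheorem}[Theorem \ref{thm:fg}]\label{mt3}
Let $R$ be an excellent normal local ring that satisfies $(S_3)$ and has rational singularities in codimension two. Then $\Cl(R)$ is finitely generated. This applies to every excellent local ring that is pseudo-rational, or is a splinter of residue characteristic $p>0$.
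\end{maintheorem}

This covers excellent $F$-rational rings, so it answers Polstra's question in every dimension. It also covers complete BCM-rational rings. Completions of local log-regular rings are splinters, so it contains \cite[Main Theorem 2]{INS25}, with the $p$-torsion included and with no condition on the residue field or on $\widehat{R^{\sh}}[\frac1p]$. Unlike \cite{Mar20} and \cite{CLMST}, it gives no explicit bound on the torsion. We also prove a global version (Corollary \ref{cor:global}) and show that excellence is needed for splinters (Proposition \ref{prop:example}).

The proof of Main Theorem \ref{mt1} uses neither resolution of singularities nor a local Picard scheme. By Gabber's weak local uniformization, up to a finitely generated group all divisor classes come from $R$-points of one affine scheme of finite type. Popescu's theorem covers these points, and their limits, by countably many smooth families. Some family has positive measure for an invariant measure on the group of classes, and this forces algebraic equivalence to have finite index. The use of ultrapowers in approximation problems goes back to \cite{BDLD79} and \cite{Pop86}. The last step is akin to the study of groups covered by countably many type-definable sets in \cite{NP06}.

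In \S\ref{sec:approx} we define $\NS(R)$ and construct the smooth families. Main Theorems \ref{mt1} and \ref{mt2} are proved in \S\ref{sec:NS} and \S\ref{sec:DCG}. The applications are in \S\ref{sec:app}.

\medskip
\noindent\textbf{Convention}:
\begin{itemize}
\item Local rings are Noetherian. The maximal ideal and residue field of a local ring $R$ are $\fm$ and $k$. If $R$ is excellent and normal, so are its Henselization $R^{\rm h}$ and strict Henselization $R^{\sh}$. In that case $U\subseteq\Spec R$ denotes the regular locus.
\item For an $R$-scheme $P$, we write $P_k$ for the closed fiber and $P_U$ for the preimage of $U$.
\item An open set is \emph{big} if its complement has codimension at least two. If $A$ is a Noetherian normal domain and $V\subseteq\Spec A$ is big and regular, then $H^0(V,\cO)=A$ and $\Cl(A)=\Pic(V)$. We write these groups additively.
\item We use freely that a flat local map of normal local rings is injective on class groups.
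\end{itemize}

\section{Algebraic equivalence and approximation}\label{sec:approx}

We introduce algebraic equivalence in \S\ref{ss:alg} and recall completed ultrapowers in \S\ref{ss:ultra}. The main result of this section is Proposition \ref{prop:measure} in \S\ref{ss:measure}.

\subsection{The N\'eron--Severi group of a local ring}\label{ss:alg}

\begin{definition}\label{def:NS}
Let $R$ be a local ring.
\begin{enumerate}
\item A \emph{parameter space} over $R$ is a smooth affine $R$-scheme $P$ such that $P_k$ is non-empty and connected (hence irreducible).
\item Suppose that $R$ is excellent and normal. For $\cL\in\Pic(P_U)$ and $a\in P(R)$, we have a class $a^*\cL\in\Pic(U)=\Cl(R)$. Let $\Cl^0(R)$ be the subgroup generated by all $a^*\cL-a'^*\cL$, where $P$ is a parameter space, $\cL\in\Pic(P_U)$ and $a,a'\in P(R)$. Set $\NS(R):=\Cl(R)/\Cl^0(R)$.
\end{enumerate}
\end{definition}

If $P$ is any smooth affine $R$-scheme, each connected component of $P_k$ is the closed fiber of a principal open subset of $P$. Indeed, one inverts a lift of the corresponding idempotent.

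\begin{lemma}\label{lem:localize}
Let $R$ be an excellent normal local ring and $\fp\in\Spec R$. Then $\Cl^0(R)$ maps into $\Cl^0(R_\fp)$.
\end{lemma}

\begin{proof}
Let $P$ be a parameter space and $a,a'\in P(R)$. The union of those connected components of fibers that meet $a$ is open (\cite[IV, 15.6.5]{EGA}). It contains $P_k$, and hence the image of $a'$. So $a(\fp)$ and $a'(\fp)$ lie on one component of the fiber over $\fp$. A principal open subset of $P\otimes_RR_\fp$ having this component as its closed fiber is a parameter space containing both sections.
\end{proof}

\subsection{Completed ultrapowers}\label{ss:ultra}

\begin{theorem}\label{thm:PA}
The following assertions hold.
\begin{enumerate}
\item \textup{(Popescu \cite{Pop86})} If $A\to B$ is a regular map of Noetherian rings, then $B$ is a filtered colimit of smooth $A$-algebras.
\item \textup{(Andr\'e \cite{And74})} A flat local map of local rings with excellent source and geometrically regular closed fiber is regular.
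\end{enumerate}
\end{theorem}

\begin{construction}[cf.\ \cite{Sch10}]\label{con:ultra}
Fix an ultrafilter on a set $I$, and let $A^*$ denote the corresponding ultrapower of a ring $A$. For a local ring $R$, set
\[
R^\sharp:=\varprojlim_n\,(R/\fm^n)^*.
\]
There is a natural map $R^I\to R^\sharp$. So if $T$ is an affine $R$-scheme, a family $(a_\nu)_{\nu\in I}$ in $T(R)$ defines a point of $T(R^\sharp)$, which we call its \emph{limit}.
\end{construction}

\begin{lemma}\label{lem:ultra}
The ring $R^\sharp$ is a complete local ring with $R^\sharp/\fm^nR^\sharp=(R/\fm^n)^*$. If $R$ is excellent, then $R\to R^\sharp$ is regular.
\end{lemma}

\begin{proof}
Since $\fm$ is finitely generated, $(R/\fm^{n+1})^*\otimes_RR/\fm^n=(R/\fm^n)^*$. Hence $R^\sharp$ is $\fm$-adically complete with the stated quotients. As $k^*$ is a field, $R^\sharp$ is Noetherian and local. The ring $(R/\fm^n)^*$ is a filtered colimit of products of copies of $R/\fm^n$, so it is flat over $R/\fm^n$. By the local criterion, $R^\sharp$ is flat over $R$. Finally, $k^*\otimes_kk'=(k')^*$ is a field for every finite extension $k'/k$, so Theorem \ref{thm:PA} (2) applies.
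\end{proof}

We recall how this gives a form of strong Artin approximation (\cite{PP75}, \cite{Pop86}).

\begin{corollary}\label{cor:strong}
Let $R$ be an excellent Henselian local ring. If a finite system of polynomial equations over $R$ is solvable modulo $\fm^n$ for every $n$, then it is solvable in $R$.
\end{corollary}

\begin{proof}
Along a non-principal ultrafilter on $\mathbb N$, the limit of the approximate solutions is a solution in $R^\sharp$. By Theorem \ref{thm:PA} (1), there is a solution in a smooth $R$-algebra that maps to $R^\sharp$. This algebra has a $k^*$-point, hence a $k$-point, hence an $R$-point.
\end{proof}

\subsection{Smooth families of positive measure}\label{ss:measure}

\begin{lemma}\label{lem:countable}
Every finite subset of an excellent ring $R$ lies in a countable Noetherian subring $R_0$ such that $R_0\to R$ is regular.
\end{lemma}

\begin{proof}
Consider the following conditions on a subring $R_0$.
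\begin{enumerate}
\item For $a_1,\dots,a_n\in R_0$, the $R$-module of relations among the $a_i$ is generated by elements of $R_0^n$, and $(a_1,\dots,a_n)R\cap R_0=(a_1,\dots,a_n)R_0$.
\item Let $F\subseteq R_0[X_1,\dots,X_n]$ be finite, and suppose that $C:=R[X]/(F)$ is non-zero. Then some $g\in R_0[X]$ is non-zero in $C$ and has the following property: $g$ is nilpotent in $C$ if $C$ is not reduced, and $C[\frac1g]$ is regular if $C$ is reduced.
\end{enumerate}
By excellence, a polynomial $g$ as in (2) always exists in $R[X]$. Thus a countable subring presents countably many requirements, and each is met by adjoining finitely many elements of $R$. Repeating this countably often and taking the union, we obtain a countable $R_0$ that contains the given set and satisfies (1) and (2).

By (1) and the equational criterion, $R_0\to R$ is faithfully flat. In particular $R_0$ is Noetherian. Let $\kappa$ be a finite extension of a residue field of $R_0$, and write $\kappa=\Frac C_0$ for a domain $C_0=R_0[X]/(F)$. Then $C_0$ is a subring of $C=C_0\otimes_{R_0}R$, so the element $g$ from (2) is not nilpotent. Therefore $C[\frac1g]$ is regular, and so is its localization $\kappa\otimes_{R_0}R$.
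\end{proof}

By a \emph{measure} on a set we mean a finitely additive probability measure defined on all subsets.

\begin{proposition}\label{prop:measure}
Let $R$ be an excellent Henselian local ring and $T$ an affine $R$-scheme of finite type. Let $\Gamma$ be a set with a measure $\mu$, and let $e:\Gamma\to T(R)$ be any map. Then there are a parameter space $P$, an $R$-morphism $\pi:P\to T$ and $\varepsilon>0$ such that the sets
\[
\Gamma_n(\pi):=\{L\in\Gamma\mid e(L)\equiv\pi(a)\bmod\fm^n\text{ for some }a\in P(R)\}
\]
satisfy $\mu(\Gamma_n(\pi))\ge\varepsilon$ for all $n\ge1$.
\end{proposition}

\begin{proof}
Choose $R_0$ as in Lemma \ref{lem:countable} such that $T$ descends to an affine $R_0$-scheme $T_0$ of finite type. Up to isomorphism, there are only countably many morphisms $Q\to T_0$ with $Q$ smooth and affine over $R_0$. For each of them and each component of $Q\otimes_{R_0}k$, choose a principal open subset of $Q\otimes_{R_0}R$ with that closed fiber. This gives a countable list of parameter spaces with morphisms $\pi_i:P_i\to T$, indexed by positive integers.

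Form $R^\sharp$ with a non-principal ultrafilter on $\mathbb N$. The composite $R_0\to R\to R^\sharp$ is regular. So by Theorem \ref{thm:PA} (1), every point of $T(R^\sharp)$ lifts to $P_i(R^\sharp)$ for some $i$.

Suppose that no $\pi_i$ has the required property. Choose $n_i$ with $\mu(\Gamma_{n_i}(\pi_i))<2^{-i}$. For each $\nu$ we can then pick
\[
L_\nu\in\Gamma\setminus\bigcup_{i\le\nu}\Gamma_{n_i}(\pi_i).
\]
The limit of $(e(L_\nu))_\nu$ lifts to some $P_i(R^\sharp)$. Reduce this lift modulo $\fm^{n_i}$. Since $P_i$ and $T$ are finitely presented, for infinitely many $\nu$ the point $e(L_\nu)\bmod\fm^{n_i}$ lifts to $P_i(R/\fm^{n_i})$. The map $P_i(R)\to P_i(R/\fm^{n_i})$ is surjective, because $P_i$ is smooth and $R$ is Henselian. Thus $L_\nu\in\Gamma_{n_i}(\pi_i)$ for some $\nu\ge i$, a contradiction.
\end{proof}

\section{The local N\'eron--Severi theorem}\label{sec:NS}

In \S\ref{ss:bounded} we show that, up to a finitely generated group, divisor classes are described by matrices of fixed size and fixed trace. In \S\ref{ss:proofNS} we apply Proposition \ref{prop:measure} to the scheme of such matrices.

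\subsection{Bounded divisor classes}\label{ss:bounded}

We use the following two results.

\begin{theorem}[Gabber, {\cite[VII, 1.1 and II, 3.2.1]{ILO14}}]\label{thm:Gabber}
Let $X$ be an excellent Noetherian integral scheme. There exist a proper surjective generically finite morphism $Z\to X$ with $Z$ integral, a finite open covering $Z=\bigcup Z_i$, and $X$-morphisms $g_i:Z_i\to X_i$, where each $X_i$ is regular and integral, and is dominant, generically finite and of finite type over $X$.
\end{theorem}

\begin{theorem}\label{thm:Fujita}
Let $Z$ be a projective scheme over a local ring $R$, with an ample line bundle $\cA$. Call $\cN\in\Pic(Z)$ numerically trivial if it has degree zero on every curve in $Z_k$.
\begin{enumerate}
\item \textup{(\cite{Kle66}, applied to the geometric closed fiber)} The quotient of $\Pic(Z)$ by the numerically trivial bundles is finitely generated. If $\cN$ is numerically trivial, then $\chi(Z_k,\cN\otimes\cA^n)=\chi(Z_k,\cA^n)$ for all $n$.
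\item \textup{(Fujita, Keeler \cite[Theorem 1.5]{Kee03})} For each coherent sheaf $\cF$ there is $n_0$ such that $H^i(Z,\cF\otimes\cN\otimes\cA^n)=0$ for all $i>0$, all $n\ge n_0$ and all numerically trivial $\cN$.
\end{enumerate}
\end{theorem}

\begin{definition}\label{def:bounded}
Let $R$ be a Noetherian normal domain, $b\ge1$ and $0\ne c\in R$. A class in $\Cl(R)$, represented by a divisorial fractional ideal $M$, is \emph{$(b,c)$-bounded} if
\[
c=x_1y_1+\dots+x_by_b\qquad\text{for some }x_j\in M,\ y_j\in M^{-1}.
\]
This does not depend on the choice of $M$.
\end{definition}

\begin{proposition}\label{prop:bounded}
Let $R$ be an excellent normal local ring. There exist a subgroup $\Gamma\subseteq\Cl(R)$ and a pair $(b,c)$ such that $\Cl(R)/\Gamma$ is finitely generated and every class in $\Gamma$ is $(b,c)$-bounded.
\end{proposition}

\begin{proof}
\emph{Step 1: the subgroup.} Apply Theorem \ref{thm:Gabber} to $X=\Spec R$, and discard any empty $Z_i$. By Chow's lemma and normalization, we may assume that $Z$ is normal and projective over $R$. Each $g_i$ is dominant.

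Let $D\in\WDiv(X)$ be a Weil divisor. Pull the Cartier divisor $D|_U$ back to $(X_i)_U$, and let $D_i$ be its closure in $X_i$. Then $D_i$ is Cartier because $X_i$ is regular, and it depends additively on $D$. The divisors $g_i^*D_i-g_j^*D_j$ on $Z_i\cap Z_j$ are supported in $Z\setminus Z_U$, which contains only finitely many prime divisors. So the $D$ for which they all vanish form a subgroup with finitely generated quotient. For such $D$, normality of $Z$ shows that the $g_i^*D_i$ glue to a Cartier divisor $D_Z$. It depends additively on $D$ and agrees on $Z_U$ with the pullback of $D|_U$.

Let $\Delta$ be the group of those $D$ for which moreover $\cO(D_Z)$ is numerically trivial. By Theorem \ref{thm:Fujita} (1), $\WDiv(X)/\Delta$ is finitely generated. Let $\Gamma$ be the image of $\Delta$ in $\Cl(R)$.

\emph{Step 2: a uniform relation on $Z$.} Let $\cA$ be very ample on $Z$. The generic fiber of $Z\to X$ is the spectrum of a field, so every line bundle on $Z$ has a non-zero section. In particular we may regard $\cA$ as an ideal of $\cO_Z$. Choose $n_0\ge1$ as in Theorem \ref{thm:Fujita} (2) for the three sheaves $\cO_Z$, $\fm\cO_Z$ and $\cO_{Z_k}$, and put
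\[
n:=n_0+\dim Z_k,\qquad h:=\chi(Z_k,\cA^n),\qquad n':=hn+n_0.
\]
The domain $S:=H^0(Z,\cO_Z)$ is finite over $R$. So its non-zero ideal $H^0(Z,\cA^{n'})$ contains a non-zero element $c_0\in R$.

Let $D\in\Delta$ and $\cM:=\cO(D_Z)\otimes\cA^n$. By Castelnuovo--Mumford regularity, $\cM|_{Z_k}$ is globally generated. Its space of sections has dimension $h$, and a basis lifts to sections $s_1,\dots,s_h$ of $\cM$. These generate $\cM$ along $Z_k$, hence everywhere. Their Koszul complex is therefore exact. After twisting by $\cA^{n'}$, its terms are direct sums of the bundles $\cO(-iD_Z)\otimes\cA^{n'-in}$ with $0\le i\le h$, and these have no higher cohomology. Hence
\[
(s_1,\dots,s_h):H^0(Z,\cM^{-1}\otimes\cA^{n'})^{\oplus h}\to H^0(Z,\cA^{n'})
\]
is surjective. Since $\cA\subseteq\cO_Z$, we obtain in the function field $K'$ of $Z$ a relation
\begin{equation}\label{eq:c0}
c_0=\sum_{j=1}^hs_js'_j,\qquad s_j\in H^0(Z,\cO(D_Z)),\quad s_j'\in H^0(Z,\cO(-D_Z)).
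\end{equation}

\emph{Step 3: descent to $R$.} Let $K=\Frac R$. Fix a $K$-basis $\omega_1,\dots,\omega_r$ of $K'$ with $S\subseteq\bigoplus R\omega_\alpha$. Fix also a $K$-linear map $\lambda:K'\to K$ such that $\lambda(1)\in R\setminus\{0\}$ and all $\lambda(\omega_\alpha\omega_\beta)$ lie in $R$.

Put $M=H^0(U,\cO(D))$. Trivializing $D$ locally on $U$, we see that $H^0(Z,\cO(\pm D_Z))\subseteq\bigoplus M^{\pm1}\omega_\alpha$. Write $s_j=\sum x_{j\alpha}\omega_\alpha$ and $s'_j=\sum y_{j\beta}\omega_\beta$ accordingly. Applying $\lambda$ to \eqref{eq:c0} gives
\[
c_0\lambda(1)=\sum_{j,\alpha}x_{j\alpha}\Bigl(\sum_\beta\lambda(\omega_\alpha\omega_\beta)\,y_{j\beta}\Bigr).
\]
So the class of $D$ is $(hr,c_0\lambda(1))$-bounded, and this pair is independent of $D$.
\end{proof}

\subsection{Proof of Main Theorem \ref{mt1}}\label{ss:proofNS}

Let $R$ be a Noetherian normal domain and fix $(b,c)$. Let $T$ be the affine $R$-scheme of $b\times b$ matrices with trace $c$ and with all $2\times2$ minors zero. Such a matrix $e$ satisfies $e^2=ce$. So on $T[\frac1c]$ the universal matrix divided by $c$ is an idempotent of rank one. Its image is a line bundle $\cE$, whose formation commutes with base change. For $e\in T(R)$, let $\cE(e)\in\Pic(R[\frac1c])$ be its pullback.

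\begin{lemma}\label{lem:matrix}
Let $e,e'\in T(R)$ and let $M$ be a divisorial fractional ideal. Suppose that there are $u_{hj}\in M$ and $v_{il}\in M^{-1}$ with
\begin{equation}\label{eq:system}
e_{ij}\,e'_{hl}=v_{il}\,u_{hj}\qquad(1\le h,i,j,l\le b).
\end{equation}
Then $M[\frac1c]\cong\cE(e)\otimes\cE(e')^{-1}$.
\end{lemma}

\begin{proof}
We have $\sum_{i,l}v_{il}u_{li}=c^2$, so the $u_{hj}$ generate $M[\frac1c]$. By \eqref{eq:system}, the Kronecker product of $e$ with the transpose of $e'$ is the product of the non-zero column $(v_{il})$ and the row $(u_{hj})$. Its image over $R[\frac1c]$ is therefore isomorphic to $M[\frac1c]$. That image is also $\cE(e)\otimes\cE(e')^{-1}$, since transposing an idempotent dualizes its image.
\end{proof}

\begin{theorem}\label{thm:NS}
Let $R$ be an excellent Henselian normal local ring. Then $\NS(R)$ is finitely generated.
\end{theorem}

\begin{proof}
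Take $\Gamma$ and $(b,c)$ from Proposition \ref{prop:bounded}, and let $T$ be as above. For each $L\in\Gamma$, choose $x_j^L,y_j^L$ as in Definition \ref{def:bounded} and put
\[
e(L):=(y_i^Lx_j^L)_{i,j}\in T(R).
\]
Abelian groups are amenable (\cite{vN29}), so $\Gamma$ carries a translation invariant measure $\mu$. Let $\pi:P\to T$ and $\varepsilon$ be given by Proposition \ref{prop:measure}, and write $\Gamma_n=\Gamma_n(\pi)$. Since $P_U$ is regular, the restriction of $\pi^*\cE$ to $P_U[\frac1c]$ extends to some $\cL\in\Pic(P_U)$. Let $\Lambda$ be the kernel of $\Cl(R)\to\Cl(R[\frac1c])$. It is generated by the finitely many height one primes containing $c$. We claim that
\begin{equation}\label{eq:claim}
\bigcap_{n\ge1}(\Gamma_n-\Gamma_n)\subseteq\Cl^0(R)+\Lambda.
\end{equation}

Let $L$ lie in the intersection, and let $M$ represent it. Consider \eqref{eq:system} with $e=\pi(a)$ and $e'=\pi(a')$, in the unknowns $a,a'\in P(R)$, $u_{hj}\in M$ and $v_{il}\in M^{-1}$. After choosing equations for $P$ and generators of $M$ and $M^{-1}$, this is a finite system of polynomial equations over $R$.

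Given $n$, write $L=A-B$ with $A,B\in\Gamma_n$. Rescaling the ideal $M_A$ that represents $A$, together with the $x_j^A$ and $y_j^A$, does not change $e(A)$. So we may assume that $M_A$ is the reflexive hull of $MM_B$. Then
\[
u_{hj}:=y_h^Bx_j^A\in M,\qquad v_{il}:=y_i^Ax_l^B\in M^{-1}
\]
satisfy $e(A)_{ij}e(B)_{hl}=v_{il}u_{hj}$. By the definition of $\Gamma_n$, our system is thus solvable modulo $\fm^n$. By Corollary \ref{cor:strong} it has an exact solution. Lemma \ref{lem:matrix} then gives $L-(a^*\cL-a'^*\cL)\in\Lambda$, which proves \eqref{eq:claim}.

Now take $L_1,\dots,L_s\in\Gamma$ with $s\varepsilon>1$. For each $n$, the sets $L_i+\Gamma_n$ have measure at least $\varepsilon$, so two of them meet. The $\Gamma_n$ decrease, so one pair $i\ne j$ works for all $n$. By \eqref{eq:claim}, $L_i-L_j\in\Cl^0(R)+\Lambda$. Hence $\Gamma$ has finite image in $\Cl(R)/(\Cl^0(R)+\Lambda)$. Since $\Lambda$ and $\Cl(R)/\Gamma$ are finitely generated, so is $\NS(R)$.
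\end{proof}

\section{Rings with discrete divisor class group}\label{sec:DCG}

In \S\ref{ss:leading} we set up the infinitesimal study of classes on a power series ring, in the manner of Danilov \cite{Dan70}. In \S\ref{ss:sh} we use norms to pass from $R$ to $R^{\sh}$. Danilov's conjecture is proved in \S\ref{ss:Danilov}.

\subsection{Leading forms}\label{ss:leading}

Let $A$ be a Noetherian normal domain, $V\subseteq\Spec A$ a big regular open set, and $B=A\llbracket\mathbf t\rrbracket$ with $\mathbf t=(t_1,\dots,t_r)$. Put $V_n:=V\times\Spec\mathbb Z[\mathbf t]/(\mathbf t)^{n+1}$. The ring $B$ is regular at the points of $V_0=V$, so a class $L\in\Cl(B)$ restricts to $L_n\in\Pic(V_n)$. The map $L\mapsto L_0$ is a retraction of $\Cl(A)\to\Cl(B)$. Thus $A$ has DCG if and only if, for $r=1$, $L_0=0$ implies $L=0$.

Since $H^0(V_n,\cO)=B/(\mathbf t)^{n+1}$, global units lift from $V_{m-1}$ to $V_m$. So for $m\ge1$ there is an exact sequence
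\[
0\to H^1(V,\cO)\otimes_{\mathbb Z}\mathbb Z[\mathbf t]_m\to\Pic(V_m)\to\Pic(V_{m-1}),
\]
where $\mathbb Z[\mathbf t]_m$ denotes the forms of degree $m$. We write $1+\xi(\mathbf t)$ for the image of a form $\xi(\mathbf t)$. If $L_m=1+\xi(\mathbf t)$ with $\xi\ne0$, we say that $L$ has \emph{order} $m$ and \emph{leading form} $\xi(\mathbf t)$ on $V$. Every $L_n$ with $n\ge m$ is then given by a cocycle with values in $1+(\mathbf t)^m$ whose part of degree $m$ represents $\xi$.

We pull classes back along localizations of $A$, and along substitutions without constant term, by taking the reflexive hull of the base change. This induces the usual pullback on the $L_n$.

\begin{lemma}\label{lem:leading}
Let $L\in\Cl(B)$ be non-zero with $L_0=0$. Then $L$ has finite order. Moreover, there are $w_1,\dots,w_r\ge1$ such that the substitution $t_i\mapsto t^{w_i}$ takes $L$ to a non-zero class of $A\llbracket t\rrbracket$.
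\end{lemma}

\begin{proof}
Here ``finite order'' refers to the order just defined. Suppose that all $L_n$ are trivial. As units lift, we can choose compatible trivializations. Let $M$ represent $L$. We obtain $B$-linear maps $\alpha:M\to B$ and $\beta:M^{-1}\to B$, where $B=\varprojlim H^0(V_n,\cO)$, with $\alpha(x)\beta(y)=xy$. So $\alpha$ and $\beta$ are multiplication by $u$ and $u^{-1}$ for some $u\in\Frac B$. Then $uM$ and its inverse both lie in $B$. This forces $uM=B$, a contradiction.

Let $m$ be the order of $L$, and take $w_i=N+(m+1)^i$ with $N\gg0$. The monomials of degree $m$ have distinct weights, all smaller than the weights of monomials of higher degree. The pullback of $L$ therefore has as leading form the lowest non-zero term of $\xi(t^{w_1},\dots,t^{w_r})$.
\end{proof}

\begin{lemma}\label{lem:norm}
Let $A\subseteq A'$ be a finite extension of Noetherian normal domains such that the preimage $V'$ of $V$ is regular. For $\ell\ge1$, embed $A\llbracket u\rrbracket$ in $A'\llbracket t\rrbracket$ by $u=t^\ell$, and let $\Nm$ be the pushforward of divisor classes. If $L\in\Cl(A'\llbracket t\rrbracket)$ satisfies $L_{\ell m}=1+\xi t^{\ell m}$ on $V'$, then
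\[
\Nm(L)_m=1+\ell\Tr(\xi)u^m,
\]
where $\Tr:H^1(V',\cO)\to H^1(V,\cO)$ is the trace.
\end{lemma}

\begin{proof}
Both power series rings are regular at the points over $V_0$. So over some neighborhood of $V_0$ the extension is finite locally free and $L$ is invertible. There $\Nm$ is the norm of line bundles, which commutes with base change to $V_m$. Over $V_m$, the class $L$ is given by a cocycle $1+u^mz$ with $z|_{t=0}$ representing $\xi$. Its norm is $1+\ell\Tr(z|_{t=0})u^m$.
\end{proof}

\begin{lemma}\label{lem:Cl0}
Let $R$ be an excellent normal local ring with $\Cl^0(R)\ne0$. Then there are a parameter space $P$, a section $a$ and $\cL\in\Pic(P_U)$ such that $a^*\cL=0$, while $\cL$ is non-zero on the completion $R\llbracket\mathbf t\rrbracket$ of $P$ along $a$. In particular, $R$ does not have DCG.
\end{lemma}

\begin{proof}
Suppose that no such triple exists. Let $P$, $a$ and $\cL$ be arbitrary, and let $\zeta$ be the generic point of $P_k$. Then $\cL-a^*\cL$ vanishes in $\Cl(R\llbracket\mathbf t\rrbracket)$, hence in $\Cl(\cO_{P,a(\fm)})$, hence in $\Cl(\cO_{P,\zeta})$. Since $\Cl(R)\to\Cl(\cO_{P,\zeta})$ is injective, $a^*\cL$ is independent of $a$. Thus $\Cl^0(R)=0$, a contradiction. The last assertion follows from Lemma \ref{lem:leading}.
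\end{proof}

\subsection{Passage to the strict Henselization}\label{ss:sh}

\begin{proposition}\label{prop:sh}
If an excellent normal local ring $R$ has DCG, then $\Cl^0(R^{\sh})=0$.
\end{proposition}

\begin{proof}
Suppose not, and take $(P,a,\cL)$ over $R^{\sh}$ as in Lemma \ref{lem:Cl0}.

\emph{Step 1: a class over a finite extension of $R$.} After shrinking $P$ around $a$, the Jacobian criterion lets us write
\[
P=\Spec R^{\sh}[\mathbf t,\mathbf y]/(y_1-G_1,\dots,y_s-G_s),\qquad G_j\in(\mathbf t)+(\mathbf y)^2,
\]
with $a$ the origin. The data, and the triviality of $a^*\cL$, descend to $(P',a,\cL')$ over an \'etale $R$-subalgebra $R'\subseteq R^{\sh}$. Let $S$ be the normalization of $R$ in $\Frac R'$. By Zariski's main theorem, we may assume that $R'=S[\frac1f]$ with $f\in S$.

The class of $\cL'$ on $R'\llbracket\mathbf t\rrbracket$ is non-zero. Choose weights $w_i$ for it as in Lemma \ref{lem:leading}, and choose $d$ such that all $f^dG_j$ have coefficients in $S$. Substitute
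\[
t_i=(f^{2d}t)^{w_i},\qquad y_j=f^dy_j'.
\]
The equations become $y'_j=G'_j$ with $G'_j\in(t)+(\mathbf y')^2\subseteq S[t,\mathbf y']$, and iteration solves them in $tS\llbracket t\rrbracket$. So the resulting map $\cO(P')\to R'\llbracket t\rrbracket$ factors through $S\llbracket t\rrbracket[\frac1f]$. As $f$ is a unit of $R'$, the pullback of $\cL'$ to $R'\llbracket t\rrbracket$ is non-zero. Pull $\cL'$ back to $S\llbracket t\rrbracket[\frac1f]$, extend it to a class $L\in\Cl(S\llbracket t\rrbracket)$, and subtract $L_0$. Then $L_0=0$, and $L$ is non-zero on $R'\llbracket t\rrbracket$.

\emph{Step 2: normalizing the leading form.} Choose a big open set $V\subseteq U$ whose preimage $W\subseteq\Spec S$ is regular. Let $\xi t^m$ be the leading form of $L$ on $W$, and let $m'\ge m$ be the order on $W[\frac1f]$. Substituting $f^Nt$ for $t$ multiplies $\xi$ by $f^{Nm}$ and preserves $m'$. If $m<m'$, then $\xi$ is killed by a power of $f$, so such a substitution increases $m$. We may therefore assume that $m=m'$. After one more substitution, $f$ is a non-zerodivisor on the non-zero module
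\[
H:=S\xi\subseteq H^1(W,\cO).
\]
Next apply Lemma \ref{lem:norm} with $A=A'=S$, taking for $\ell$ the largest divisor of $m$ that is invertible in $R$. This leaves $H$ unchanged, and lets us assume that $m$ is a power of the characteristic exponent of $k$.

\emph{Step 3: taking norms to $R$.} For $\sigma\in S$, substitute $\sigma t$ for $t$ in $L$ and push forward to $R\llbracket t\rrbracket$. Since $R$ has DCG, Lemma \ref{lem:norm} with $\ell=1$ gives
\begin{equation}\label{eq:trace}
\Tr(\sigma^m\xi)=0\qquad\text{for all }\sigma\in S.
\end{equation}
Let $\fp$ be minimal in the support of the finite $R$-module $H$. Then $H_\fp$ has finite length, so $f$ acts bijectively on it. Hence $H\otimes_R\kappa(\fp)$ is a cyclic module over $E:=S[\frac1f]\otimes_R\kappa(\fp)$. The ring $E$ is a quotient of $S_\fp$ and is finite \'etale over $\kappa(\fp)$. It is spanned by $m$-th powers. In characteristic zero this follows by polarization, and in characteristic $p$ it holds because $m$ is a power of $p$. By Nakayama's lemma and \eqref{eq:trace}, the trace vanishes on $H_\fp$.

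Let $R''$ be a strict Henselization of $R_\fp$. Then $S\otimes_RR''$ is a finite product of local rings $S_i$. The modules $H\otimes_RR''\subseteq H^1(W,\cO)\otimes_RR''$ decompose accordingly. Choose $i$ such that the component $H_i$ is non-zero. Since $f$ acts bijectively on $H_i$, it is a unit in $S_i$. So $S_i$ is finite \'etale over $R''$, that is, $S_i=R''$. But then the trace is injective on $H_i$, a contradiction.
\end{proof}

\subsection{Proof of Main Theorem \ref{mt2}}\label{ss:Danilov}

For the converse we need two lemmas.

\begin{lemma}\label{lem:divisible}
Let $R$ be an excellent strictly Henselian normal local ring, and let $n\ge1$ be invertible in $R$. Then $\Cl^0(R)\subseteq n\Cl(R)$.
\end{lemma}

\begin{proof}
Let $q:P\to\Spec R$ be a parameter space and $\cL\in\Pic(P_U)$. Let $j:U\to\Spec R$ and $j':P_U\to P$ be the inclusions, and consider the \'etale sheaf $\cF=R^2j_*\mu_n$. By the Kummer sequence, $\Cl(R)/n\Cl(R)$ embeds in $H^2(U,\mu_n)$, which is the stalk of $\cF$ at the closed point.

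By smooth base change, $R^2j'_*\mu_n=q^*\cF$. So $c_1(\cL)$ defines a global section of $q^*\cF$, and its value at $a(\fm)$ is $c_1(a^*\cL)$ for every $a\in P(R)$. The sheaf $q^*\cF$ is constant on the connected scheme $P_k$. Hence this value is independent of $a$.
\end{proof}

\begin{lemma}\label{lem:dense}
Let $R$ be an excellent normal local ring, $P$ an integral parameter space, and $\cL\in\Pic(P_U)$. Put $I:=\{a\in P(R)\mid a^*\cL=0\}$, and suppose that the points $a(\fm)$ with $a\in I$ are dense in $P_k$. Then $\cL$ vanishes in $\Cl(\cO_{P,z})$ for every $z\in P(k)$.
\end{lemma}

\begin{proof}
Let $M$ be a divisorial fractional ideal of $\cO(P)$ representing $\cL$. Choose generators $x_1,\dots,x_b$ of $M$ and $y_1,\dots,y_b$ of $M^{-1}$, and put $e=(y_ix_j)$. On $P_U$, the matrix $e$ factors as a surjection $\cO^b\to\cL$ followed by a locally split injection $\cL\to\cO^b$. For $a\in I$, it follows that $e(a)$ is the product of a column and a row with entries in $H^0(U,\cO)=R$.

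Choose an ultrafilter on $I$ that contains $\{a\mid a(\fm)\in\Omega\}$ for every non-empty open $\Omega\subseteq P_k$. The limit $a^\sharp\in P(R^\sharp)$ of the family $(a)_{a\in I}$ sends the closed point to the generic point $\zeta$ of $P_k$. The matrix $e(a^\sharp)$ is again the product of a column and a row, now over $R^\sharp$. It vanishes nowhere over $U$, so the pullback of $\cL$ to $(\Spec R^\sharp)_U$ is trivial. The ring $R^\sharp$ is normal by Lemma \ref{lem:ultra}, and $\cO_{P,\zeta}\to R^\sharp$ is flat by the fiberwise criterion over $R$. Hence $\cL$ vanishes in $\Cl(\cO_{P,\zeta})$.

The completion of $R$ is normal, and $\cO_{P,z}$ is formally smooth over $R$ with the same residue field. In this situation the Ramanujam--Samuel theorem (\cite[IV, 21.14.1]{EGA}) says that $\Cl(\cO_{P,z})\to\Cl(\cO_{P,\zeta})$ is injective. This proves the lemma.
\end{proof}

\begin{theorem}\label{thm:Danilov}
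For an excellent normal local ring $R$, the following conditions are equivalent.
\begin{enumerate}
\item $R$ has DCG.
\item $\Cl^0(R^{\sh})=0$.
\item $\Cl(R^{\sh})$ is finitely generated.
\end{enumerate}
They imply that $\Cl(R)$ is finitely generated.
\end{theorem}

\begin{proof}
Proposition \ref{prop:sh} gives (1)$\Rightarrow$(2), and Theorem \ref{thm:NS} gives (2)$\Rightarrow$(3). The last assertion holds because $\Cl(R)\subseteq\Cl(R^{\sh})$.

(3)$\Rightarrow$(1): The map $\Cl(R\llbracket t\rrbracket)\to\Cl(R^{\sh}\llbracket t\rrbracket)$ is injective and compatible with $L\mapsto L_0$. So we may assume that $R=R^{\sh}$. Let $L\in\Cl(R\llbracket t\rrbracket)$. The map $R\to R\llbracket t\rrbracket$ is regular, so $L$ is a line bundle over $U$. By Theorem \ref{thm:PA} (1), it is the pullback of some $\cL\in\Pic(P_U)$ along a morphism $\Spec R\llbracket t\rrbracket\to P$, where $P$ is smooth and affine over $R$. The closed point maps to a point $z\in P(k)$. Shrinking around $z$, we may assume that $P$ is an integral parameter space.

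Let $\ell$ be a prime that is invertible in $R$. Since $\Cl(R)$ is finitely generated, $\bigcap_n\ell^n\Cl(R)$ is finite. By Lemma \ref{lem:divisible}, the function $a\mapsto a^*\cL$ takes finitely many values on $P(R)$. Now $P(R)\to P(k)$ is surjective, and $P(k)$ is dense in the irreducible scheme $P_k$ because $k$ is separably closed. So one value $L'\in\Cl(R)$ is taken on a set of sections with dense image in $P_k$. By Lemma \ref{lem:dense}, $\cL-L'$ vanishes in $\Cl(\cO_{P,z})$. Therefore $L$ is the image of $L'$.
\end{proof}

\section{Applications to divisor class groups}\label{sec:app}

We prove Main Theorem \ref{mt3} in \S\ref{ss:splinter}, give its global form in \S\ref{ss:global}, and examine the role of excellence in \S\ref{ss:example}. We consider the following condition on an excellent normal ring or scheme.
\begin{itemize}
\item[$(\ast)$] It satisfies $(S_3)$, and each of its two-dimensional local rings has a resolution $Y$ with $H^1(Y,\cO_Y)=0$.
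\end{itemize}
This condition ascends along regular maps of excellent rings. Indeed, $(S_3)$ ascends. A prime of height two lies either over a regular point, or over a prime of height two, and in the second case we base change the resolution.

\subsection{Pseudo-rational rings and splinters}\label{ss:splinter}

The next lemma is essentially due to Danilov (\cite{Dan70}; see also \cite{Lip79}).

\begin{lemma}\label{lem:star}
An excellent normal local ring $R$ satisfying $(\ast)$ has DCG.
\end{lemma}

\begin{proof}
Otherwise, by Lemma \ref{lem:leading}, some $L\in\Cl(R\llbracket t\rrbracket)$ has a leading form $\xi t^m$ with $0\ne\xi\in H^1(U,\cO)=H^2_J(R)$, where $J$ defines the singular locus. Let $\fp\supseteq J$ be minimal in the support of $R\xi$. Since $H^i_J(R)=0$ for $i<2$, we have
\[
H^2_\fp(R_\fp)=H^0_\fp\bigl(H^2_J(R)_\fp\bigr)\ne0.
\]
So $\fp$ has height two by $(S_3)$. Localizing at $\fp$, we may assume that $\dim R=2$.

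Let $Y$ be a resolution with $H^1(Y,\cO_Y)=0$. It contains $U$ as an open subset. The scheme $Y\otimes_RR\llbracket t\rrbracket$ is regular, so $L$ extends to a line bundle on it. Dividing by the pullback of its restriction to $t=0$, we may assume that this extension is trivial modulo $t$. As $H^1(Y,\cO_Y)=0$, it is then trivial modulo $t^{m+1}$. Thus $\xi=0$, a contradiction.
\end{proof}

An excellent local ring $R$ of dimension $d$ is \emph{pseudo-rational} (\cite{LT81}) if it is normal and Cohen--Macaulay, and
\begin{equation}\label{eq:pseudo}
H^d_\fm(R)\to H^d_\fm(\RG(Y,\cO_Y))
\end{equation}
is injective for every proper birational $Y\to\Spec R$ with $Y$ normal. It suffices to check this for normalized blow-ups. In dimension two it is equivalent to having a rational singularity (\cite[\S2]{LT81}).

A local ring is a \emph{splinter} if it is a direct summand of every finite algebra that is surjective on spectra. Such a ring is a normal domain. We use the following theorem, in which $A^+$ is the absolute integral closure.

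\begin{theorem}[Hochster--Huneke \cite{HH92}, Bhatt {\cite[Theorem 5.1]{Bha20}}]\label{thm:plus}
Let $(A,\fn)$ be an excellent normal local ring of residue characteristic $p>0$. Then $H^i_\fn(A^+)=0$ for $i<\dim A$.
\end{theorem}

The following facts are known, and we include the short proofs. The argument for (1) is that of Ma and Schwede \cite[Proposition 3.7]{MS21}.

\begin{lemma}\label{lem:pseudo}
Let $R$ be an excellent local ring.
\begin{enumerate}
\item If $R$ is a splinter of residue characteristic $p>0$, then it is pseudo-rational.
\item If $R$ is pseudo-rational, then it satisfies $(\ast)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): The maps $H^i_\fm(R)\to H^i_\fm(R^+)$ are injective, so $R$ is Cohen--Macaulay by Theorem \ref{thm:plus}. Let $B$ be the normalized Rees algebra of a non-zero ideal, $Y=\Proj B$, and $\fn=\fm+B_+$. The triangle
\[
\RG_{B_+}(B)_0\to R\to\RG(Y,\cO_Y)
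\]
shows that the kernel of \eqref{eq:pseudo} lies in the image of the map $H^d_\fn(B_\fn)\to H^d_\fm(R)$ induced by $B\to B/B_+=R$. The surjection $B_\fn\to R$ extends to a map $(B_\fn)^+\to R^+$. Since $\dim B_\fn=d+1$, Theorem \ref{thm:plus} shows that this image dies in $H^d_\fm(R^+)$. So it is zero.

(2): Let $\fp$ have height two. Choose a system of parameters $y_1,y_2,z_3,\dots,z_d$ with $y_1,y_2\in\fp$, and let $Y$ be a normalized blow-up of $\Spec R$. Suppose that a class $[r/(y_1y_2)^h]\in H^2_{(y)}(R)$ dies in $H^2_{(y)}(\RG(Y,\cO_Y))$. Its cup product with $[1/(z_3\cdots z_d)^n]$ lies in the kernel of \eqref{eq:pseudo}. As $R$ is Cohen--Macaulay, we get $r\in(y_1^h,y_2^h,z_3^n,\dots,z_d^n)$ for all $n$, so the class is zero. Localizing this injectivity at $\fp$ shows that $R_\fp$ is pseudo-rational, and hence rational.
\end{proof}

\begin{theorem}\label{thm:fg}
Let $R$ be an excellent local ring. Then $\Cl(R)$ is finitely generated in each of the following cases.
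\begin{enumerate}
\item $R$ is normal and satisfies $(\ast)$.
\item $R$ is pseudo-rational.
\item $R$ is a splinter of residue characteristic $p>0$.
\item $R$ is $F$-rational, or is complete and BCM-rational.
\end{enumerate}
The same holds for any local ring whose completion is of one of these types.
\end{theorem}

\begin{proof}
Case (1) follows from Lemma \ref{lem:star} and Theorem \ref{thm:Danilov}. Cases (2) and (3) reduce to it by Lemma \ref{lem:pseudo}. The rings in (4) are pseudo-rational by \cite{Smi97} and \cite[Proposition 3.7]{MS21}. The last assertion follows from $\Cl(R)\subseteq\Cl(\widehat R)$.
\end{proof}

The last assertion applies to local log-regular rings of positive residue characteristic, since their completions are splinters (\cite[Theorem 17.3.12]{GR}, \cite[\S2.3]{INS25}).

\subsection{Weil divisors modulo Cartier divisors}\label{ss:global}

For complex varieties with rational singularities, the following finite generation is due to Kawamata (\cite[Lemma 1.1]{Kaw88}).

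\begin{corollary}\label{cor:global}
Let $X$ be a normal integral scheme of finite type over an excellent local ring, and suppose that $X$ satisfies $(\ast)$. Then the group $\WDiv(X)/\CDiv(X)$ of Weil divisors modulo Cartier divisors is finitely generated. In particular, there is $N\ge1$ such that $ND$ is Cartier for every $\mathbb Q$-Cartier Weil divisor $D$.
\end{corollary}

\begin{proof}
First let $R$ be any excellent normal local ring. We claim that $\Cl(R)$ has finitely generated image in $\prod_\fp\Cl(R_\fp)$, where $\fp$ runs over the primes such that $R_\fp$ satisfies $(\ast)$. Since $(\ast)$ ascends along regular maps, we may replace $R$ by $R^{\rm h}$. For such $\fp$, Lemmas \ref{lem:star} and \ref{lem:Cl0} give $\Cl^0(R_\fp)=0$. By Lemma \ref{lem:localize}, the image is a quotient of $\NS(R)$. So the claim follows from Theorem \ref{thm:NS}.

Passing to a finite open covering, we may assume that $X$ is affine. Embed it as an open subset in a normal integral scheme $\overline X$ that is projective over the base. Let $B$ be the section ring of a very ample line bundle on $\overline X$. It is an excellent normal domain, $B_0$ is semi-local, and $\Spec B\setminus V(B_+)$ is a $\mathbb G_m$-torsor over $\overline X$.

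For $D\in\WDiv(X)$, let $D_B$ be the closure of its pullback in $\Spec B$. For $x\in X$, let $\fp_x$ be the corresponding homogeneous prime. Then $B_{\fp_x}$ satisfies $(\ast)$, and $D$ is Cartier at $x$ if and only if $D_B$ is principal at $\fp_x$. Each $\fp_x$ lies in one of the finitely many maximal ideals containing $B_+$. It remains to apply the claim to the localizations of $B$ at these ideals.
\end{proof}

\subsection{A non-excellent example}\label{ss:example}

\begin{proposition}\label{prop:example}
For every prime $p$, there is a three-dimensional Gorenstein local splinter $A$ of characteristic $p$ such that $\Cl(A)$ has infinite rank.
\end{proposition}

\begin{proof}
Let $C=\mathbb F_p\llbracket x,y,z,w\rrbracket/(xy)$ and $G=\{(x),(y),(x,y)\}$. This finite set of non-maximal primes is stable under generization and contains the associated primes of $C$. Its members meet the prime ring only in zero. Under these conditions, Charters and Loepp \cite[Lemma 2.8]{CL04} construct a local domain $A$ with completion $C$ and generic formal fiber $G$, such that $A/I=C/IC$ for every non-zero ideal $I$. In particular, every prime $\fq\notin G$ of $C$ equals $(\fq\cap A)C$.

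We show that $A$ is a splinter. It suffices to split a finite extension of domains $A\subseteq S$. Choose an $A$-linear map $S\to A$ sending $1$ to some $c\ne0$. As $c\notin(x,y)$, some monomial $z^iw^j$ occurs in $c$. Take $p^e>\max(i,j)$. In the monomial basis of $\mathbb F_p\llbracket x,y,z,w\rrbracket$ over its subring of $p^e$-th powers, the coordinate of $z^iw^j$ induces a $C$-linear map $F^e_*C\to C$ that sends $c$ to a unit. The composite
\[
A\to S\to F^e_*S\to F^e_*A\to F^e_*C\to C
\]
is then a unit multiple of the completion map, so it is pure. Hence $A\to S$ is pure, and therefore split.

For an irreducible $g\in\mathbb F_p\llbracket z,w\rrbracket$, put $\fp_g=(x,g)C\cap A$. This prime has height one, and non-associate $g$ give distinct primes. Suppose that a finite sum $\sum n_g\fp_g$ is the divisor of $\varphi\in\Frac A$. Then $\varphi$ has order $n_g$ at $(x,g)$, and it is a unit at all other height one primes of $C$, including $(x,y)$. So $\varphi$ is a unit in the regular ring $C/(y)$, and a unit times $\prod g^{n_g}$ on $C/(x)$. Restricting both descriptions to $C/(x,y)=\mathbb F_p\llbracket z,w\rrbracket$ shows that all $n_g$ vanish. The classes of the $\fp_g$ are therefore linearly independent.
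\end{proof}

\end{document}
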